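\documentclass[reqno]{siamart220329}

\usepackage{amsfonts,amsmath,amssymb}
\newtheorem*{observation}{Observation}
\newsiamremark{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathcal{T}}

\title{Alexandrov's theorem on almost every slice of a Banach space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an almost everywhere version of Alexandrov's theorem in infinite dimensions. On a separable Banach space with modulus of smoothness of power type $2$, every continuous convex function is twice G\^ateaux differentiable at a dense set of points of almost every member of any parallel family of closed affine subspaces of finite codimension. This property characterizes such spaces up to renorming, and the exceptional sets that occur are exactly the Lebesgue null sets. The proof applies linear perturbations to a high root of a nonnegative function.
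\end{abstract}

\begin{keywords}
Alexandrov's theorem, convex function, second-order differentiability, Stegall's variational principle, tilt perturbation, quadratic growth
\end{keywords}

\begin{MSCcodes}
46G05, 49J50, 46B20, 49K40, 26B25.
\end{MSCcodes}

\section{Overview of results and literature review}
A convex function on $\R^n$ has a second-order Taylor expansion almost everywhere. This theorem of Alexandrov underlies the theory of viscosity solutions and the generic validity of second-order optimality conditions. Borwein and Noll showed that no finite measure on an infinite-dimensional separable space can replace the Lebesgue measure in it. This left two problems: what remains of the words ``almost everywhere'', and in which spaces. This paper answers both for separable Banach spaces.

\subsection{Overview of results}
Let $\big(X,\|{\cdot}\|\big)$ be a nonzero separable real Banach space, $\Omega\subset X$ a nonempty open convex set and $f:\Omega\to\R$ a continuous convex function. We say that $f$ is \emph{twice differentiable} at $x\in\Omega$ if there are $v\in X^*$ and a bounded symmetric linear operator $A:X\to X^*$ such that, for every $h\in X$,
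\begin{equation}\label{expansion}
f(x+th)=f(x)+t\langle v,h\rangle+\frac{t^2}{2}\langle Ah,h\rangle+o(t^2)\quad\text{as }t\to0.
\end{equation}
The set of these points is denoted by $D(f)$.
\smallbreak
Our starting point is a device of Dom\'inguez Corella and L\^e \cite{DCL}. To deduce growth from information on linearly perturbed problems, they apply Stegall's variational principle to the $p$-th root of the functional. They use the first-order consequence of this step. It also has a second-order one.
\begin{observation}
Let $u:X\to[0,+\infty)$, $p>2$ and $\xi\in X^*$. If $z$ minimizes $u^{1/p}-\xi$ and $w:=u(z)^{1/p}>0$, then
\[
u(z+h)\ge\big(w+\langle\xi,h\rangle\big)_+^p=u(z)+pw^{p-1}\langle\xi,h\rangle+\frac{p(p-1)}{2}w^{p-2}\langle\xi,h\rangle^2+o(\|h\|^2).
\]
\end{observation}
Thus tilting the root produces curvature in a direction that we choose. A penalty added to localize $z$ enters with the factor $pw^{p-1}$, while the curvature gained carries the factor $p(p-1)w^{p-2}$. For large $p$ the gain dominates, whatever the dimension. We apply this to the gap between $f$ and a smooth majorant, and so lower the second derivative of the majorant until no improvement is possible.
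\smallbreak
The main result is the following.
\begin{theorem}\label{thm.main}
The following statements are equivalent.
\begin{itemize}
\item[(i)] (Smoothness) $X$ has an equivalent norm with modulus of smoothness of power type $2$.

\item[(ii)] (Alexandrov property) For every continuous convex function $f$ on an open convex set $\Omega\subset X$ and every continuous linear surjection $\pi:X\to\R^n$, there is a Lebesgue null set $N\subset\R^n$ such that
\[
a\in\R^n\setminus N\quad\implies\quad D(f)\cap\pi^{-1}(a)\ \text{ is dense in }\ \Omega\cap\pi^{-1}(a).
\]

\item[(iii)] (Density) For every continuous convex function $f$ on an open convex set $\Omega\subset X$, the set $D(f)$ is dense in $\Omega$.

\item[(iv)] (Existence) For every Lipschitz convex function $f:X\to\R$, the set $D(f)$ is nonempty.
\end{itemize}
\end{theorem}

\begin{remark}
For $X=\R^n$ and $\pi$ the identity, (ii) is Alexandrov's theorem, which is not used in the proof. Statement (i) holds for Hilbert spaces and for $L^q$, $\ell^q$ and $W^{m,q}$ with $2\le q<+\infty$. It fails for $c_0$, for $C[0,1]$ and for $\ell^q$ with $1\le q<2$. In $\ell^2$, statement (ii) says that for almost every choice of the first $n$ coordinates, the remaining ones can be chosen, from a dense set, so that $f$ is twice differentiable in \emph{all} directions.
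\end{remark}

\begin{remark}
Every null set $N$ occurs in (ii), and the finite rank of $\pi$, the G\^ateaux sense of \eqref{expansion} and the separability of $X$ are all needed; see Section~\ref{further}.
\end{remark}

By \cite[Theorem 1.1]{DCL}, quadratic growth at a strict minimizer is equivalent to tilt sub-stability and to a \L{}ojasiewicz-type inequality. The dual form of Theorem~\ref{thm.main} says that quadratic growth holds for almost every tilt, and that minimizers then respond differentiably to the tilt.
\begin{corollary}\label{cor.tilt}
Suppose that $X$ has an equivalent norm with modulus of convexity of power type $2$. Let $\varphi:X\to\R\cup\{+\infty\}$ be proper, lower semicontinuous, bounded below and superlinear, and let $z_1,\dots,z_n\in X$ be linearly independent. For almost every $a\in\R^n$, the following assertions hold for a dense set of $\xi$ in $\{\xi\in X^*:\langle\xi,z_i\rangle=a_i,\ i=1,\dots,n\}$.
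\begin{itemize}
\item[(i)] The function $\varphi-\xi$ has a unique minimizer $x_\xi$, and for every $R>0$ there is $\gamma>0$ such that
\[
x\in\B(x_\xi,R)\quad\implies\quad\varphi(x)-\langle\xi,x\rangle\ge\varphi(x_\xi)-\langle\xi,x_\xi\rangle+\gamma\|x-x_\xi\|^2.
\]

\item[(ii)] There is a bounded linear operator $A:X^*\to X$ with the following property. If $\zeta\in X^*$ and $x_t$ minimizes $\varphi-\xi-t\zeta$ up to an error $o(t^2)$, then $(x_t-x_\xi)/t\to A\zeta$ weakly as $t\downarrow0$.
\end{itemize}
\end{corollary}
No convexity of $\varphi$ is required. An application to tracking problems is given in Section~\ref{tracking}.

\subsection{Literature review}
The finite-dimensional theorem is in \cite{A}. Kato \cite{K} proved that a convex function on a separable Hilbert space is twice differentiable, in a generalized sense, on a dense subset of the graph of its subdifferential; this does not give \eqref{expansion}. Fabian \cite{F} studied Lipschitz smooth points, at which only a quadratic upper bound is required, and showed that they are dense under (i). Borwein and Noll \cite{BN} developed the second-order theory in Banach spaces. They showed that, on any infinite-dimensional separable space and for any finite Borel measure $\mu$, some continuous convex function has $\mu(D(f))=0$ \cite[Section 4, Example 1]{BN}. They also raised the question of existence and density of points of $D(f)$ in separable Hilbert space, which Borwein later listed among the open problems of variational analysis \cite{B}. Further negative results are in \cite{MZ,MM}.
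\smallbreak
Very recently, Wang \cite{W} exhibited infinite-dimensional spaces on which $D(f)$ is always dense, and reported that no such space was known before. We use no result of that paper. Density in Hilbert space is a special case of Theorem~\ref{thm.main}, but the contributions we claim are the almost everywhere statement (ii) and the characterization. To our knowledge, (ii) was not known in any infinite-dimensional space, including $\ell^2$. It does not follow from density, since a dense set may have null projections. It also does not follow from Fubini's theorem and \cite{A}, which give expansions only along finite-dimensional subspaces.
\smallbreak
Besides the root device of \cite[Subsection 2.4]{DCL}, several ideas are borrowed. Locating a point of differentiability by nearly optimizing a derivative is the method of Preiss \cite{P}, and measuring sets of such points through their projections comes from the same first-order theory; see \cite{LPT}. Our iteration is an ordering argument in the manner of \cite{E,BB}. Lemma~\ref{lem.barrier} is a dimension-free form of Hopf's barrier, and Lemma~\ref{lem.select} plays the role of Jensen's measure estimate \cite{J}. The smoothing in Lemma~\ref{lem.rho} is that of \cite{FWZ}. The extremal function in the proof of (iv)$\implies$(i) is a discounted version of the one in Pisier's renorming theorem \cite{Pi}.

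\section{Preliminaries}

\subsection{Notation}
We write $\B(x,r)$ for closed balls in $X$, $B_r$ for the closed Euclidean ball of radius $r$ centered at the origin of $\R^n$, and $|S|$ for the Lebesgue measure of $S\subset\R^n$. We set $s_+:=\max\{s,0\}$ and
\[
\Delta f(x,h):=f(x+h)+f(x-h)-2f(x).
\]
The subdifferential of a convex function $f$ is denoted by $\partial f$. A function $F$ is \emph{superlinear} if $F(x)/\|x\|\to+\infty$ as $\|x\|\to+\infty$.
\smallbreak
A function $u:X\to\R$ is \emph{$K$-semiconcave} if for every $y\in X$ there is $\zeta\in X^*$ such that
\begin{equation}\label{semiconcave}
u(y+h)\le u(y)+\langle\zeta,h\rangle+K\|h\|^2\quad\forall h\in X.
\end{equation}
If also $u\ge0$, then minimizing the right-hand side over $h$ gives the first inequality below, and the second follows by inserting it in \eqref{semiconcave}:
\begin{equation}\label{selfbound}
\|\zeta\|\le2\sqrt{Ku(y)},\qquad\sqrt{u(y+h)}\le\sqrt{u(y)}+\sqrt K\,\|h\|.
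\end{equation}

A continuous convex function $f$ is $L$-Lipschitz on some ball $V$ around any given point of its open domain. On $V$ it agrees with the Lipschitz convex function $x\mapsto\inf_{y\in V}\{f(y)+L\|x-y\|\}$, which is defined on all of $X$. Local questions therefore reduce to Lipschitz convex functions on $X$.

\begin{lemma}\label{lem.borel}
Let $f:X\to\R$ be Lipschitz and convex.
\begin{itemize}
\item[(i)] If $x\in D(f)$, there is $C>0$ such that $\Delta f(x,h)\le C\|h\|^2$ for all $h\in X$.
\item[(ii)] The set $D(f)$ is Borel.
\end{itemize}
\end{lemma}
\begin{proof}
(i) The function $h\mapsto\sup_{t>0}t^{-2}\Delta f(x,th)$ is finite, convex and lower semicontinuous on a Banach space, hence continuous. It is also $2$-homogeneous, so it is at most $C\|h\|^2$.

(ii) Let $Y$ be a countable dense $\mathbb Q$-linear subspace of $X$, and let $f'(x;h)$ be the directional derivative. Consider the following Borel conditions on $x$:
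\begin{itemize}
\item[(a)] $\sup_{h\in Y\setminus\{0\}}\Delta f(x,h)/\|h\|^2<+\infty$;
\item[(b)] for each $h\in Y$, the quotient $t^{-2}\big(f(x+th)-f(x)-tf'(x;h)\big)$ has a limit $q(h)$ as $t\downarrow0$ through the rationals;
\item[(c)] $q$ satisfies the parallelogram law on $Y$.
\end{itemize}
They hold on $D(f)$ by (i). Conversely, (a) implies that $f'(x;\cdot)$ is linear and that the quotients in (b) are convex functions of $h$ with values in $[0,C\|h\|^2]$. These quotients are then equi-Lipschitz on bounded sets, and they are continuous in $t>0$. By (b) and (c) they converge on all of $X$, as $t\downarrow0$, to a continuous function satisfying the parallelogram law. Such a function is a bounded quadratic form.
\end{proof}

\subsection{Test functions}
For the rest of this section we assume that the norm of $X$ has modulus of smoothness of power type $2$. Then $X$ is reflexive and $\|{\cdot}\|^2$ has a Lipschitz Fr\'echet derivative; see \cite{DGZ,FWZ}. We fix a sequence $\{e_i\}_{i\ge1}$ dense in the unit sphere.
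\smallbreak
Let $\T$ be the set of Fr\'echet differentiable functions $\Theta:X\to\R$ such that $\Theta':X\to X^*$ is Lipschitz and has a G\^ateaux derivative $\Theta''(x)$ at every $x$, with $x\mapsto\Theta''(x)h$ norm continuous for each $h$. The operators $\Theta''(x)$ are symmetric and uniformly bounded. The class $\T$ is a vector space and is stable under composition with continuous affine maps of $X$. For $\Theta\in\T$, set
\begin{gather*}
Q_\Theta(x,h):=\tfrac12\langle\Theta''(x)h,h\rangle,\qquad R_\Theta(x,h):=\Theta(x+h)-\Theta(x)-\langle\Theta'(x),h\rangle,\\
\sigma(\Theta):=\sup_{x\in X,\ \|h\|\le1}Q_\Theta(x,h),\qquad T(x,\Theta):=\sum_{i\ge1}2^{-i}Q_\Theta(x,e_i).
\end{gather*}
The functional $\sigma$ is nonnegative and subadditive, and $T(\cdot,\Theta)$ is continuous. By Taylor's formula, $R_\Theta(x,h)\le\sigma(\Theta)\|h\|^2$. Note that $\sigma$ bounds second derivatives from above only.

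\begin{lemma}\label{lem.rho}
There is $\rho\in\T$ such that $\rho(0)\le1$ and $\rho(x)\ge\|x\|^2$ for all $x\in X$.
\end{lemma}
\begin{proof}
Let $s_1,s_2,\dots$ be independent random variables with a common smooth even density $\chi$ supported in $[-1,1]$. Put $Z:=\sum_i2^{-i}s_ie_i$, $G:=\|{\cdot}\|^2$ and $\rho(x):=\mathbb E\,G(x+Z)$. Since $\|Z\|\le1$ and $Z$ is symmetric, $\rho(0)\le1$ and $\rho\ge G$. Moreover, $\rho'(x)=\mathbb E\,G'(x+Z)$ is Lipschitz.

Let $Z_i:=Z-2^{-i}s_ie_i$. Then
\[
\rho'(x+te_i)=\int_\R\mathbb E\,G'\big(x+Z_i+2^{-i}se_i\big)\,\chi(s-2^it)\,ds.
\]
Hence $\rho'$ has a derivative in the direction $e_i$ at every $x$, and this derivative is continuous in $x$. The quotients $t^{-1}(\rho'(x+th)-\rho'(x))$ are Lipschitz in $h$, uniformly in $x$ and $t$. So the directional derivative exists for every unit vector $h$, and as a function of $x$ it is a uniform limit of continuous maps. Continuous directional derivatives are linear in the direction, so $\rho\in\T$.
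\end{proof}

\subsection{Linear perturbations}
We use Stegall's principle in the following form; see \cite{S}, \cite[Section 5]{Ph} or \cite[Subsection 2.3]{DCL}.
\begin{lemma}\label{lem.stegall}
Let $X$ be reflexive, and let $F:X\to\R$ be continuous, bounded below and superlinear. Then $F-\xi$ attains its minimum for a dense set of $\xi\in X^*$.
\end{lemma}

We need to control where the minimizer lies. In finite dimensions one would use that almost every tilt is admissible. Here only a dense set of tilts is available, so we add a convex function that keeps minimizers away from a given small set.

\begin{lemma}\label{lem.brenier}
Let $O\subset\R^n$ be nonempty, open and bounded, and let $\tau>0$. There is a convex $\tau$-Lipschitz function $\psi:\R^n\to\R$ with the following property. If $a\in O$, $v\in\R^n$ and $C>0$ satisfy
\begin{equation}\label{psi.upper}
\psi(a+d)\le\psi(a)+\langle v,d\rangle+C|d|^2\quad\forall d\in\R^n,
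\end{equation}
then $|B_\tau|\le(4C)^n|O|$.
\end{lemma}
\begin{proof}
By Brenier's theorem \cite{Br}, there is a convex function $\psi_0$, differentiable almost everywhere in $O$, whose gradient pushes the normalized Lebesgue measure of $O$ forward to that of $B_\tau$. Let $O'$ be the full measure subset of $O$ on which $\nabla\psi_0$ exists and lies in $B_\tau$. Let $\psi$ be the supremum of the tangent affine functions of $\psi_0$ at the points of $O'$. Then $\psi$ is finite, convex and $\tau$-Lipschitz, and $\nabla\psi_0(a')\in\partial\psi(a')$ for $a'\in O'$.

By convexity, \eqref{psi.upper} forces $v\in\partial\psi(a)$. If $|d|\le r$, $|d'|=r$ and $v'\in\partial\psi(a+d)$, then
\[
\langle v',d'\rangle\le\psi(a+d+d')-\psi(a+d)\le\langle v,d'\rangle+4Cr^2,
\]
so $|v'-v|\le4Cr$. For small $r$ we have $a+B_r\subset O$, and $\nabla\psi_0$ maps almost all of this ball into $v+B_{4Cr}$. Therefore $|B_r|/|O|\le|B_{4Cr}|/|B_\tau|$.
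\end{proof}

Fix a continuous linear surjection $\pi:X\to\R^n$, scaled so that $\|\pi\|\le1$, and a linear right inverse $J:\R^n\to X$ of $\pi$.

\begin{lemma}\label{lem.select}
For all $C,\tau>0$ there is $\omega>0$ with the following property. Let $W:X\to\R$ be continuous, $C$-semiconcave, bounded below and superlinear. Let $R>0$ be such that
\begin{equation}\label{localize}
\|y\|\ge R\quad\implies\quad W(y)>W(0)+\tau\|y\|,
\end{equation}
and let $S\subset\R^n$ be measurable with $|B_R\setminus S|<\omega$. Then there are $z\in X$ and $\xi\in X^*$ such that
\[
\|z\|<R,\qquad\pi z\in S,\qquad\|\xi\|\le\tau,\qquad z\text{ minimizes }W-\xi\text{ over }X.
\]
\end{lemma}
\begin{proof}
Put $\omega:=|B_{\tau/2}|\,(4C\|J\|^2)^{-n}$. Choose a nonempty bounded open set $O\supset B_R\setminus S$ with $|O|<\omega$, and let $\psi$ be the $(\tau/2)$-Lipschitz function that Lemma~\ref{lem.brenier} gives for $O$. By Lemma~\ref{lem.stegall}, there are $\xi_0\in X^*$ with $\|\xi_0\|\le\tau/2$ and a minimizer $z$ of $W-\psi\circ\pi-\xi_0$. That is,
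\begin{equation}\label{min.psi}
\psi(\pi y)-\psi(\pi z)\le W(y)-W(z)-\langle\xi_0,y-z\rangle\quad\forall y\in X.
\end{equation}
Take $v\in\partial\psi(\pi z)$ and set $\xi:=\xi_0+\pi^*v$. Then $\|\xi\|\le\tau$, and \eqref{min.psi} shows that $z$ minimizes $W-\xi$. In particular $W(z)\le W(0)+\tau\|z\|$, so $\|z\|<R$ and $\pi z\in B_R$.

Now put $y=z+Jd$ in \eqref{min.psi} and use the semiconcavity of $W$. We find that $\psi$ satisfies an inequality of the form \eqref{psi.upper} at $\pi z$ with constant $C\|J\|^2$. Since $|O|<\omega$, Lemma~\ref{lem.brenier} gives $\pi z\notin O$. Hence $\pi z\in S$.
\end{proof}

\subsection{Technical lemmas}
The next lemma is the quantitative form of the Observation. A function that is almost zero at the origin and positive at $e$ can be touched from below with a definite curvature in the direction $e$, while the loss of curvature in any other direction is an arbitrarily small fraction of the gain.

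\begin{lemma}\label{lem.barrier}
Let $K,c>0$ and $\theta\in(0,1)$, and let $e\in X$ be a unit vector. There are $\delta,\varepsilon_0,\omega>0$ with the following property. Let $u:X\to[0,+\infty)$ be $K$-semiconcave with
\[
u(0)\le\delta\quad\text{and}\quad u(e)\ge c,
\]
and let $S\subset\R^n$ be measurable with $|B_4\setminus S|<\omega$. Then there are $z\in X$, $b\in\T$ and $\varepsilon\ge\varepsilon_0$ such that
\begin{itemize}
\item[(i)] $\|z\|<4$ and $\pi z\in S$;
\item[(ii)] $b\le u$ on $X$ and $b(z)=u(z)$;
\item[(iii)] $Q_b(z,e)\ge\varepsilon$ and $\sigma(-b)\le\theta\varepsilon$.
\end{itemize}
\end{lemma}
\begin{proof}
\emph{Choice of constants.} Let $r:=\min\{1,\sqrt{c/K}/6\}$. By \eqref{selfbound}, $u$ is continuous and
\begin{equation}\label{bump}
u\ge c/4\quad\text{on }\B(e,3r).
\end{equation}
Take $e^*\in X^*$ with $\|e^*\|=\langle e^*,e\rangle=1$. Put $s(y):=\langle e^*,y\rangle-1$ and $\Pi y:=y-\langle e^*,y\rangle e$, so that $y-e=s(y)e+\Pi y$ and $\Pi e=0$. Define $P\in\T$ by
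\[
P(y):=\tfrac18\big(s(y)^2+\rho(\Pi y/r)\big),
\]
and let $M:=\sigma(P)$. By Lemma~\ref{lem.rho},
\begin{equation}\label{P.bounds}
P(0)\le\frac14,\qquad P(y)\ge\frac{\|\Pi y\|^2}{8r^2},\qquad P(y)\ge\frac{\|y-e\|^2}{16}.
\end{equation}
Choose $p\ge3$ so large that
\begin{equation}\label{p.large}
(5/8)^p<c/4\quad\text{and}\quad2M\le\theta(p-1)r^2/256.
\end{equation}
Set $\delta:=8^{-p}$, $\tau:=r/32$ and $\varepsilon_0:=p(p-1)8^{2-p}r^2/256$. Let $\omega$ be given by Lemma~\ref{lem.select} for this $\tau$ and for $C:=K\delta^{1/p-1}/p+M$.
\smallbreak
\emph{Tilting the root.} Consider
\[
W:=(u+\delta)^{1/p}+P.
\]
The function $t\mapsto(t+\delta)^{1/p}$ is concave and increasing on $[0,+\infty)$, with slope at most $\delta^{1/p-1}/p$. Hence $W$ is $C$-semiconcave. It is nonnegative and superlinear, and $W(0)\le(2\delta)^{1/p}+1/4\le1/2$. If $\|y\|\ge4$, then $\|y-e\|\ge3\|y\|/4$, and so
\[
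W(y)\ge\frac18+\frac{9\|y\|}{64}>\frac12+\frac{\|y\|}{32}\ge W(0)+\tau\|y\|.
\]
Lemma~\ref{lem.select} with $R=4$ gives $\xi$ with $\|\xi\|\le\tau$ and a minimizer $z$ of $W-\xi$ that satisfies (i).

Put $w:=(u(z)+\delta)^{1/p}$. Since $W(z)\le W(0)+4\tau\le5/8$, we have $1/8\le w\le5/8$ and $P(z)\le1/2$. By \eqref{p.large}, $u(z)<c/4$, so $\|z-e\|>3r$ by \eqref{bump}. By \eqref{P.bounds}, $\|\Pi z\|\le2r$. It follows that $|s(z)|>r$.

Define $g\in\T$ by $g(y):=w+P(z)-P(y)+\langle\xi,y-z\rangle$. The minimality of $z$ reads
\begin{equation}\label{g.minorant}
g\le(u+\delta)^{1/p}\ \text{ on }X,\qquad g(z)=w.
\end{equation}
Moreover, $Q_g(y,h)\ge-M\|h\|^2$ for all $y$ and $h$, and since $\Pi e=0$,
\begin{equation}\label{g.slope}
|\langle g'(z),e\rangle|=\big|\langle\xi,e\rangle-s(z)/4\big|\ge r/4-\tau\ge r/8.
\end{equation}

\emph{Undoing the root.} Let $\phi\in C^2(\R)$ be given by $\phi(t)=t_+^p$ for $t\le w$ and
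\[
\phi''(t)=p(p-1)w^{p-2}\Big(1-\frac{(p-1)(t-w)}{2w}\Big)_+\quad\text{for }t\ge w.
\]
Then $\phi$ is convex, $0\le\phi'\le2pw^{p-1}$, and $\phi(t)\le t_+^p$ for all $t$. Set $b:=\phi\circ g-\delta$. The set $\{g>0\}$ is bounded, so $g$ and $g'$ are bounded on it, and $\phi'(g)=\phi''(g)=0$ off it. Hence $b\in\T$. Assertion (ii) follows from \eqref{g.minorant}. By the chain rule,
\[
Q_b(y,h)=\tfrac12\phi''(g(y))\langle g'(y),h\rangle^2+\phi'(g(y))\,Q_g(y,h).
\]
Put $\varepsilon:=p(p-1)w^{p-2}r^2/256$, so that $\varepsilon\ge\varepsilon_0$. By \eqref{p.large} and $w\le1$, we have $2pw^{p-1}M\le\theta\varepsilon$. Therefore $\sigma(-b)\le\theta\varepsilon$. Finally, \eqref{g.slope} gives $Q_b(z,e)\ge2\varepsilon-\theta\varepsilon\ge\varepsilon$.
\end{proof}

We call a measurable set $S\subset\R^n$ \emph{density open} if each of its points is a Lebesgue density point of $S$. For a measurable set $E$, let $E^\circ$ be the set of points of $E$ that are density points of $E$. By Lebesgue's theorem, $|E\setminus E^\circ|=0$, and so $E^\circ$ is density open. If $S$ is density open, $a\in S$ and $R>0$, then
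\begin{equation}\label{blowup}
\big|B_R\setminus t^{-1}(S-a)\big|\longrightarrow0\quad\text{as }t\downarrow0.
\end{equation}
The last lemma is a simple case of the Lusin--Menchoff theorem.

\begin{lemma}\label{lem.density}
If $S$ is density open and $a\in S$, there is a density open set $S'$ with $a\in S'$ and $\overline{S'}\subset S$.
\end{lemma}
\begin{proof}
For $m\ge0$, choose a compact subset $F_m$ of $S\cap\{2^{-m-1}\le|\cdot-a|\le2^{-m}\}$ that omits measure at most $2^{-m(n+1)}$ of this set. Then $F:=\{a\}\cup\bigcup_mF_m$ is a closed subset of $S$, and $|(S\setminus F)\cap(a+B_r)|=O(r^{n+1})$ as $r\downarrow0$. So $a$ is a density point of $F$, and we take $S':=F^\circ$.
\end{proof}

\section{Proofs}

\subsection{A point over a set of positive measure}
The main implication of Theorem~\ref{thm.main} rests on the following statement.

\begin{proposition}\label{prop.main}
Suppose that the norm of $X$ has modulus of smoothness of power type $2$, and let $\pi:X\to\R^n$ be a continuous linear surjection. Let $f:X\to\R$ be convex and $L$-Lipschitz, let $V\subset X$ be open, and let $E\subset\pi(V)$ be measurable with $|E|>0$. Then there is $\bar x\in V\cap D(f)$ with $\pi\bar x\in E$. Moreover, if $\bar v$ and $A$ are the derivatives of $f$ at $\bar x$, then
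\begin{equation}\label{strong}
\lim_{t\downarrow0}\ \sup_{v\in\partial f(\bar x+th)}\Big\|\frac{v-\bar v}{t}-Ah\Big\|=0\quad\forall h\in X.
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $\|\pi\|\le1$. Call $(x,\Theta)\in X\times\T$ a \emph{contact pair} if $\Theta\ge f$ on $X$ and $\Theta(x)=f(x)$. In that case $x$ minimizes $\Theta-v$ for every $v\in\partial f(x)$. Hence
\begin{equation}\label{contact}
\partial f(x)=\{\Theta'(x)\}\quad\text{and}\quad T(x,\Theta)\ge0.
\end{equation}

\noindent\textbf{Step 1.} \emph{A first contact pair.} Let $S_0:=E^\circ$, which is nonempty, and pick $x'\in V$ with $\pi x'\in S_0$. For $t>0$, put
\[
W(y):=\rho(y)-t^{-1}\big(f(x'+ty)-f(x')\big).
\]
This function is $\sigma(\rho)$-semiconcave, $W(0)\le1$ and $W(y)\ge\|y\|^2-L\|y\|$. So \eqref{localize} holds with $\tau=1$ and $R=L+3$, for every $t$. By \eqref{blowup}, for small $t$ we have $\B(x',Rt)\subset V$ and Lemma~\ref{lem.select} applies with $S=t^{-1}(S_0-\pi x')$. Let $z$ and $\xi$ be as in that lemma, and let $m$ be the minimum of $W-\xi$. Define
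\[
x_0:=x'+tz,\qquad\Theta_0(x'+ty):=f(x')+t\big(\rho(y)-\langle\xi,y\rangle-m\big).
\]
Then $(x_0,\Theta_0)$ is a contact pair, $x_0\in V$ and $\pi x_0\in S_0$.
\smallbreak
\noindent\textbf{Step 2.} \emph{The iteration.} We construct contact pairs $(x_k,\Theta_k)$, open balls $V_k\subset V$ centered at $x_k$ of radius at most $2^{-k}$, and density open sets $S_k\ni\pi x_k$. Writing $T_k:=T(x_k,\Theta_k)$, we require that
\begin{equation}\label{Vk}
T(x,\Theta_k)\le T_k+2^{-k}\quad\forall x\in V_k.
\end{equation}
By continuity, \eqref{Vk} holds as soon as $V_k$ is small; this determines a choice of $V_0$. Given the data of index $k$, let $\mathcal C_k$ be the set of contact pairs $(x,\Theta)$ such that
\begin{equation}\label{competitor}
x\in V_k,\qquad\pi x\in S_k,\qquad\sigma(\Theta-\Theta_k)\le T_k-T(x,\Theta).
\end{equation}
It contains $(x_k,\Theta_k)$. Let $m_k\in[0,T_k]$ be the infimum of $T$ over $\mathcal C_k$, and choose $(x_{k+1},\Theta_{k+1})\in\mathcal C_k$ with $T_{k+1}\le m_k+2^{-k}$. Then choose $V_{k+1}$ with $\overline{V_{k+1}}\subset V_k$, and use Lemma~\ref{lem.density} to choose $S_{k+1}$ with $\overline{S_{k+1}}\subset S_k$.

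The sequence $\{x_k\}$ converges to a point $\bar x$, and the inclusions of closures give
\begin{equation}\label{limit.in}
\bar x\in V_k\quad\text{and}\quad\pi\bar x\in S_k\qquad\forall k\ge0.
\end{equation}
In particular, $\bar x\in V$ and $\pi\bar x\in E$. Since $\sigma\ge0$, the numbers $T_k$ decrease to some $T_\infty\ge0$. Put $\eta_k:=T_k-T_\infty$. Then
\begin{equation}\label{gaps}
\eta_k\longrightarrow0\quad\text{and}\quad T_k-m_k\le T_k-T_{k+1}+2^{-k}\longrightarrow0.
\end{equation}
By \eqref{competitor} and subadditivity, $\sigma(\Theta_l-\Theta_k)\le\eta_k$ for all $l\ge k$. In particular, $\sigma(\Theta_k)\le\sigma(\Theta_0)+T_0$.
\smallbreak
\noindent\textbf{Step 3.} \emph{The gap at the limit point.} Let $v_l:=\Theta_l'(x_l)$. By \eqref{contact}, $\|v_l\|\le L$, and for $l\ge k$ and $h\in X$,
\[
0\le f(x_l+h)-f(x_l)-\langle v_l,h\rangle\le R_{\Theta_l}(x_l,h)\le R_{\Theta_k}(x_l,h)+\eta_k\|h\|^2.
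\]
Let $\bar v$ be a weak cluster point of $\{v_l\}$, and put $R(h):=f(\bar x+h)-f(\bar x)-\langle\bar v,h\rangle$. Passing to the limit in $l$, we obtain
\begin{equation}\label{upper}
0\le R(h)\le R_{\Theta_k}(\bar x,h)+\eta_k\|h\|^2\quad\forall h\in X,\ \forall k\ge0.
\end{equation}
For $t>0$, define
\begin{equation}\label{ukt}
u_{k,t}(y):=t^{-2}\big(R_{\Theta_k}(\bar x,ty)-R(ty)\big)+\eta_k\rho(y).
\end{equation}
By \eqref{upper}, $u_{k,t}\ge0$, and clearly $u_{k,t}(0)\le\eta_k$. Since $R$ is convex, $u_{k,t}$ is $K$-semiconcave with
\[
K:=1+\sigma(\Theta_0)+T_0+T_0\,\sigma(\rho),
\]
a constant independent of $k$ and $t$. More precisely, for any $v\in\partial f(\bar x+ty)$, inequality \eqref{semiconcave} holds at $y$ with
\begin{equation}\label{zeta}
\zeta=\frac{\Theta_k'(\bar x+ty)-\Theta_k'(\bar x)}{t}-\frac{v-\bar v}{t}+\eta_k\rho'(y).
\end{equation}

\noindent\textbf{Step 4.} \emph{The gap closes in each direction.} Let $\alpha_k(h):=\limsup_{t\downarrow0}u_{k,t}(h)$. We claim that $\alpha_k(e_j)\to0$ as $k\to+\infty$, for every $j$.

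Fix $j$ and $c>0$. Let $\delta,\varepsilon_0,\omega$ be given by Lemma~\ref{lem.barrier} for $K$, $c$, $e=e_j$ and $\theta:=2^{-j-2}$. By \eqref{gaps}, all large $k$ satisfy
\begin{equation}\label{k.large}
\eta_k\le\delta,\qquad2^{-k}+2\eta_k\sigma(\rho)\le\theta\varepsilon_0,\qquad T_k-m_k<\theta\varepsilon_0.
\end{equation}
Fix such a $k$. By \eqref{limit.in} and \eqref{blowup}, all small $t>0$ satisfy
\[
\B(\bar x,4t)\subset V_k\quad\text{and}\quad|B_4\setminus S|<\omega,\quad\text{where }S:=t^{-1}(S_k-\pi\bar x).
\]
Suppose that $u_{k,t}(e_j)\ge c$ for one of these $t$. Let $z$, $b$ and $\varepsilon$ be given by Lemma~\ref{lem.barrier} for $u_{k,t}$ and $S$. Put $x:=\bar x+tz$, and define $\Theta$ by
\[
\Theta(\bar x+ty):=f(\bar x)+t\langle\bar v,y\rangle+R_{\Theta_k}(\bar x,ty)+t^2\eta_k\rho(y)-t^2b(y).
\]
Then $\Theta\in\T$ and $(\Theta-f)(\bar x+ty)=t^2\big(u_{k,t}(y)-b(y)\big)$. So $(x,\Theta)$ is a contact pair, with $x\in V_k$ and $\pi x\in S_k$. Furthermore,
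\[
Q_\Theta(\bar x+ty,h)=Q_{\Theta_k}(\bar x+ty,h)+\eta_kQ_\rho(y,h)-Q_b(y,h).
\]
Lemma~\ref{lem.barrier}(iii) gives $T(z,b)\ge2^{-j}\varepsilon-\theta\varepsilon=3\theta\varepsilon$ and
\[
\sigma(\Theta-\Theta_k)\le\eta_k\sigma(\rho)+\theta\varepsilon.
\]
Using \eqref{Vk}, \eqref{k.large} and $\varepsilon\ge\varepsilon_0$, we get
\[
T_k-T(x,\Theta)\ge3\theta\varepsilon-2^{-k}-\eta_k\sigma(\rho)\ge2\theta\varepsilon+\eta_k\sigma(\rho).
\]
The last two displays show that $(x,\Theta)\in\mathcal C_k$, and hence that $T_k-m_k\ge2\theta\varepsilon_0$. This contradicts \eqref{k.large}. Thus $\alpha_k(e_j)\le c$ for all large $k$, and the claim is proved.

By \eqref{selfbound}, $\sqrt{\alpha_k(h)}\le\sqrt{\alpha_k(e_j)}+\sqrt K\|h-e_j\|$. Since $\{e_j\}$ is dense in the unit sphere, $\alpha_k(h)\to0$ for every unit vector $h$.
\smallbreak
\noindent\textbf{Step 5.} \emph{The second derivative.} Let $A_k:=\Theta_k''(\bar x)$ and $\|h\|=1$. By \eqref{selfbound} and \eqref{zeta},
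\begin{equation}\label{grad.est}
\limsup_{t\downarrow0}\ \sup_{v\in\partial f(\bar x+th)}\Big\|\frac{v-\bar v}{t}-A_kh\Big\|\le2\sqrt{K\alpha_k(h)}+\eta_k\|\rho'(h)\|,
\end{equation}
and the right-hand side tends to zero as $k\to+\infty$. The subdifferentials are nonempty, so $\{A_kh\}$ is a Cauchy sequence. By homogeneity, $Ah:=\lim_kA_kh$ exists for every $h\in X$. The operator $A$ is linear and symmetric, and it is bounded by the Banach--Steinhaus theorem. Letting $k\to+\infty$ in \eqref{grad.est} gives \eqref{strong}. Finally, \eqref{ukt} yields, for $\|h\|=1$,
\[
\limsup_{t\downarrow0}\big|t^{-2}R(th)-\tfrac12\langle A_kh,h\rangle\big|\le\alpha_k(h)+\eta_k\rho(h).
\]
Letting $k\to+\infty$, and then replacing $h$ by its real multiples, we obtain \eqref{expansion} at $\bar x$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}
The first part below derives the almost everywhere statement from Proposition~\ref{prop.main}, the second is immediate, and the third constructs a function without points of twice differentiability.
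\smallbreak
\noindent\textbf{Part 1.} (i)$\implies$(ii). The set $D(f)$ does not depend on the equivalent norm, so we use the one given by (i). Choose a countable base $\{V^i\}$ of the topology of $\Omega$ such that $f$ agrees on each $V^i$ with a Lipschitz convex function on $X$. The set $\pi(V^i)$ is open. The set $D(f)\cap V^i$ is Borel by Lemma~\ref{lem.borel}, so its image under $\pi$ is analytic and hence Lebesgue measurable \cite[Theorem 21.10]{Ke}. Thus
\[
N_i:=\pi(V^i)\setminus\pi\big(D(f)\cap V^i\big)
\]
is measurable, and Proposition~\ref{prop.main} shows that it cannot have positive measure. Let $N:=\bigcup_iN_i$. If $a\notin N$, every $V^i$ that meets $\pi^{-1}(a)$ also meets $D(f)\cap\pi^{-1}(a)$.
\smallbreak
\noindent\textbf{Part 2.} (ii)$\implies$(iii)$\implies$(iv). Take $n=1$ and any nonzero functional $\pi$. The image under $\pi$ of a nonempty open subset of $\Omega$ is not contained in $N$, so that subset meets $D(f)$. The second implication is trivial.
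\smallbreak
\noindent\textbf{Part 3.} (iv)$\implies$(i). Suppose that (i) fails. We claim that for all $K,R>0$ there is a convex $1$-Lipschitz function $F:X\to\mathbb R$ such that
\begin{equation}\label{rough}
\forall x\in\B(0,R)\quad\exists h\in X:\qquad\Delta F(x,h)>2K\|h\|^2.
\end{equation}
Let $\mathcal K$ be the set of even convex $1$-Lipschitz functions $F$ on $X$ for which $F-\|{\cdot}\|$ is nonnegative and bounded. It is complete for the uniform distance. Define
\[
\mathcal SF(x):=\sup_{h\in X}\Big\{\tfrac12\big(F(x+h)+F(x-h)\big)-K\|h\|^2\Big\}.
\]
For $F\in\mathcal K$ we have $F\le\mathcal SF\le F+1/(4K)$, and $\mathcal S$ is a nonexpansive self-map of $\mathcal K$. By the contraction principle, for each $\beta\in(0,1)$ there is $F_\beta\in\mathcal K$ with $F_\beta=\beta\mathcal SF_\beta+(1-\beta)\|{\cdot}\|$. Equivalently,
\begin{equation}\label{bellman}
\sup_{h\in X}\Big\{\tfrac12\Delta F_\beta(x,h)-K\|h\|^2\Big\}=\frac{1-\beta}{\beta}\big(F_\beta(x)-\|x\|\big)\quad\forall x\in X.
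\end{equation}
If $F_\beta>\|{\cdot}\|$ on $\B(0,R)$ for some $\beta$, then \eqref{rough} holds with $F=F_\beta$.

Suppose instead that each $F_\beta$ equals $\|{\cdot}\|$ at some point of $\B(0,R)$. Then $F_\beta(0)\le2R$, so $\|{\cdot}\|\le F_\beta\le\|{\cdot}\|+2R$. Let $G$ be the pointwise limit of $F_\beta$ along an ultrafilter converging to $\beta=1$. It is even, convex and $1$-Lipschitz, with $G\ge\|{\cdot}\|$ and $G(0)\le2R$. By \eqref{bellman}, $\Delta G(x,h)\le2K\|h\|^2$ for all $x$ and $h$. Put $B:=2R+1$, and let $\|{\cdot}\|_G$ be the Minkowski functional of $\{G\le G(0)+1\}$. This is a norm with $\|{\cdot}\|/B\le\|{\cdot}\|_G\le\|{\cdot}\|$.

We estimate its modulus of smoothness. Let $\|x\|_G=1$ and $v\in\partial G(x)$. Then $G(x)=G(0)+1$, so $\langle v,x\rangle\ge1$, and $\nu:=v/\langle v,x\rangle$ has norm at most $1$. Let $C:=16K(1+2B)^2$ and $\|h\|\le\min\{1/4,1/C\}$. Set
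\[
\lambda:=1+\langle\nu,h\rangle+C\|h\|^2,\qquad y:=(x+h)/\lambda.
\]
Then $|\lambda-1|\le2\|h\|\le1/2$ and $y-x=\lambda^{-1}\big(h-(\lambda-1)x\big)$. Hence $\|y-x\|\le2(1+2B)\|h\|$ and $\langle v,y-x\rangle=-\lambda^{-1}\langle v,x\rangle C\|h\|^2\le-C\|h\|^2/2$. It follows that
\[
G(y)\le G(x)+\langle v,y-x\rangle+\Delta G(x,y-x)\le G(x)+\big(8K(1+2B)^2-C/2\big)\|h\|^2=G(x).
\]
Thus $\|x+h\|_G\le\lambda$. Adding the same estimate for $-h$ gives
\[
\|x+h\|_G+\|x-h\|_G\le2+2CB^2\|h\|_G^2
\]
for all small $h$, uniformly in $x$. So (i) holds, contrary to assumption, and the claim is proved.

For $m\ge1$, let $F^m$ satisfy \eqref{rough} with $K=4^m$ and $R=m$. The function
\[
f:=\sum_{m\ge1}2^{-m}\big(F^m-F^m(0)\big)
\]
is convex and $1$-Lipschitz, and $\Delta f\ge2^{-m}\Delta F^m$ for each $m$. Consequently,
\begin{equation}\label{nowhere}
\sup_{h\ne0}\frac{\Delta f(x,h)}{\|h\|^2}=+\infty\quad\forall x\in X.
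\end{equation}
By Lemma~\ref{lem.borel}(i), $D(f)=\emptyset$, so (iv) fails. This completes the proof of the theorem.

\subsection{Proof of Corollary~\ref{cor.tilt}}
\begin{proof}
The space $X$ is reflexive, $X^*$ is separable, and $X^*$ satisfies (i) of Theorem~\ref{thm.main} by the duality between the moduli of convexity and smoothness \cite{DGZ}. The Fenchel conjugate $\varphi^*$ is convex and bounded on bounded sets, hence continuous. Apply Theorem~\ref{thm.main}(ii) to $\varphi^*$ and $\pi\xi:=(\langle\xi,z_i\rangle)_{i=1}^n$. It remains to verify (i) and (ii) for each $\xi\in D(\varphi^*)$. Let $x_\xi\in X$ and $A:X^*\to X$ be the first and second derivatives of $\varphi^*$ at $\xi$.
\smallbreak
(i) By Lemma~\ref{lem.borel}(i), applied locally, there are $C,r>0$ such that $\varphi^*(\xi+\zeta)\le\varphi^*(\xi)+\langle\zeta,x_\xi\rangle+C\|\zeta\|^2$ for $\|\zeta\|\le r$. Fenchel's inequality then gives, for all $x\in X$,
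\begin{align*}
\varphi(x)-\langle\xi,x\rangle+\varphi^*(\xi)&\ge\sup_{\|\zeta\|\le r}\big\{\langle\zeta,x-x_\xi\rangle-C\|\zeta\|^2\big\}\\
&\ge\min\Big\{\frac{\|x-x_\xi\|^2}{4C},\frac{r\|x-x_\xi\|}{2}\Big\}.
\end{align*}
The infimum of the left-hand side is zero. So every minimizing sequence converges to $x_\xi$, which is a minimizer by lower semicontinuity. The same inequality gives the growth estimate.
\smallbreak
(ii) For $\zeta'\in X^*$ and $s>0$, the choice of $x_t$ gives
\[
\varphi^*\big(\xi+t(\zeta+s\zeta')\big)\ge\varphi^*(\xi+t\zeta)+ts\langle\zeta',x_t\rangle-o(t^2).
\]
Expanding both conjugates by \eqref{expansion} and dividing by $st^2$, we obtain
\[
\limsup_{t\downarrow0}\Big\langle\zeta',\frac{x_t-x_\xi}{t}\Big\rangle\le\langle\zeta',A\zeta\rangle+\frac s2\langle\zeta',A\zeta'\rangle.
\]
Let $s\downarrow0$, and then replace $\zeta'$ by $-\zeta'$.
\end{proof}

\section{Further discussion}\label{further}

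\subsection{The exceptional set}
Nothing more can be said about the size of the set $N$ in Theorem~\ref{thm.main}(ii).

\begin{proposition}
Let $\pi:X\to\R^n$ be a continuous linear surjection and let $N\subset\R^n$ be a null set. There is a Lipschitz convex function $f:X\to\R$ with $D(f)\cap\pi^{-1}(N)=\emptyset$.
\end{proposition}
\begin{proof}
For $m\ge1$, choose a nonempty bounded open set $O_m\supset N\cap B_m$ with $|O_m|<(4m)^{-n}|B_{2^{-m}}|$. Let $\psi_m$ be given by Lemma~\ref{lem.brenier} for $O_m$ and $\tau=2^{-m}$, normalized by $\psi_m(0)=0$. Put $f:=\sum_m\psi_m\circ\pi$.

Suppose that $x\in D(f)$ and $a:=\pi x\in N$. By Lemma~\ref{lem.borel}(i) and a right inverse of $\pi$, there is $C>0$ with $\Delta\psi_m(a,d)\le C|d|^2$ for all $d$ and $m$. Then \eqref{psi.upper} holds for $\psi_m$ with any $v\in\partial\psi_m(a)$. Lemma~\ref{lem.brenier} gives $C>m$ for every $m\ge|a|$, which is absurd.
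\end{proof}

\subsection{On the hypotheses}
The first three remarks record known obstructions; compare \cite{BN}.

\begin{remark}
The finite rank of $\pi$ cannot be dropped. If $X$ is infinite dimensional and $\pi$ is a continuous linear injection into a separable Hilbert space, then $\pi$ is a Borel isomorphism onto its image. For any finite Borel measure on that Hilbert space, the example of \cite[Section 4]{BN} therefore gives a function $f$ for which $\pi(D(f))$ is null.
\end{remark}

\begin{remark}
The expansion \eqref{expansion} cannot be required to hold uniformly for $\|h\|\le1$. Let $f(x):=\sum_i(x_i)_+^2$ on $\ell^2$, with unit vectors $u_i$. For every $x$ and $t>0$,
\[
f(x+tu_i)-f(x-tu_i)-2t\langle f'(x),u_i\rangle\longrightarrow t^2\quad\text{as }i\to+\infty,
\]
whereas a uniform expansion would make the left-hand side $o(t^2)$ uniformly in $i$.
\end{remark}

\begin{remark}
Separability is needed. On $\ell^2(\Gamma)$ with $\Gamma$ uncountable, every point has a vanishing coordinate, and the function of the previous remark has no expansion in that direction. We do not determine which nonseparable spaces have the Alexandrov property.
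\end{remark}

\begin{remark}
Among separable reflexive spaces, the hypothesis on $X$ in Corollary~\ref{cor.tilt} is necessary. If it fails, Part~3 of the proof of Theorem~\ref{thm.main} gives a Lipschitz convex function $f$ on $X^*$ satisfying \eqref{nowhere}. Its conjugate $\varphi$ is proper, lower semicontinuous and bounded below, and has bounded domain. If $\varphi-\xi$ had quadratic growth with constant $\gamma$ on this domain, conjugation would give $\Delta f(\xi,\zeta)\le\|\zeta\|^2/(2\gamma)$ for all $\zeta$. So quadratic growth fails for every tilt.
\end{remark}

\section{An application to tracking problems}\label{tracking}
Let $H$ be a separable Hilbert space and let $\mathcal Y\subset H$ be nonempty and closed, but not necessarily convex. For a target $y_d\in H$, consider the problem
\[
(\mathcal P_{y_d})\qquad\min_{y\in\mathcal Y}\ \tfrac12\|y-y_d\|^2.
\]
A typical $\mathcal Y$ is the set of states attainable by a nonlinear control system. For the semilinear elliptic system of \cite[Section 5]{DCL}, quadratic growth in the state at a strict minimizer is equivalent to a second-order sufficient condition. The next result shows that such growth can be obtained by an arbitrarily small change of the target that leaves its first $n$ modes fixed, for almost all values of those modes.

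\begin{theorem}\label{thm.tracking}
Let $z_1,\dots,z_n\in H$ be orthonormal. For almost every $a\in\R^n$, the following assertions hold for a dense set of targets $y_d$ in $\{y\in H:\langle y,z_i\rangle=a_i,\ i=1,\dots,n\}$.
\begin{itemize}
\item[(i)] Problem $(\mathcal P_{y_d})$ has a unique solution $\bar y$, and there is $\gamma>0$ such that
\[
\tfrac12\|y-y_d\|^2\ge\tfrac12\|\bar y-y_d\|^2+\gamma\|y-\bar y\|^2\quad\forall y\in\mathcal Y.
\]
\item[(ii)] There is a bounded linear operator $A$ on $H$ such that, if $\eta\in H$ and $y_t$ solves $(\mathcal P_{y_d+t\eta})$ up to an error $o(t^2)$, then $(y_t-\bar y)/t\to A\eta$ weakly as $t\downarrow0$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\varphi(y):=\frac12\|y\|^2$ for $y\in\mathcal Y$ and $\varphi(y):=+\infty$ otherwise. Up to an additive constant, $(\mathcal P_{y_d})$ is the minimization of $\varphi-\langle y_d,\cdot\rangle$. Corollary~\ref{cor.tilt} gives (ii), and it gives (i) on bounded subsets of $\mathcal Y$. For $\|y-\bar y\|\ge4\|\bar y-y_d\|$, the inequality in (i) holds with $\gamma=1/4$ by expanding the square.
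\end{proof}

\end{document}
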